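\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Cutoff for the Exclusion Process with Labeled Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

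\begin{abstract}
In the \emph{labeled exclusion process}, $N$ distinguishable particles occupy distinct sites of the torus $(\ZZ/L\ZZ)^d$, and each jumps at rate $1$ to each empty neighboring site. Two particles never trade places directly. For every $d\geq2$ and every limiting density $\rho\in(0,1)$, we prove total variation cutoff at time $dL^2\log L/(8\pi^2D)$, where $D$ is the self-diffusion coefficient of a tagged particle. The same result holds for the exclusion process with two or more colors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sliding Puzzles and Lattice Gases}
The fifteen puzzle is scrambled by sliding numbered tiles into an empty square, and Diaconis \cite{Diaconis} asked how long random scrambling takes. If a positive fraction of the squares are empty, the puzzle becomes a lattice gas. Without their numbers, the tiles form the symmetric simple exclusion process. With their numbers, they form the basic model of tracer diffusion in a crowded medium.

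Such a system must forget both which sites are occupied and which particle is where. The first kind of information spreads by the ordinary heat equation, as if the particles did not interact. The second spreads more slowly. A particle can get past its neighbors only by going around them, and after each jump it is tempted to return to the hole it has just left. Its position satisfies no closed equation, and its diffusivity is given only by a variational formula.

In this article, we determine the time at which the labels are forgotten and show that this happens abruptly. Our starting point is the random-exposure method with which Defant \cite{Defant} proved cutoff for adjacent transpositions on a cycle. That method uses random exchanges of neighboring cards, which are forbidden here. We find substitutes for them inside the motion of the holes.

\subsection{Mixing Times and Cutoff}
Consider an irreducible continuous-time Markov chain on a finite set, with stationary distribution $\pi$. For $\eps\in(0,1)$, its \emph{mixing time} $t_{\mathrm{mix}}(\eps)$ is the first time at which, from every initial state, its law is within total variation distance $\eps$ of $\pi$. A sequence of chains indexed by $L$ has \emph{cutoff at time $t_L$} if $t_{\mathrm{mix}}(\eps)/t_L\to1$ for every $\eps\in(0,1)$.

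\subsection{Setup and Main Result}
Fix $d\geq2$ and $\rho\in(0,1)$. Let $\TT=(\ZZ/L\ZZ)^d$, and let $N=N_L$ satisfy $N/L^d\to\rho$. A state is an injection $\sigma\colon[N]\to\TT$, where $\sigma(i)$ is the position of particle $i$. An unoccupied site is a \emph{hole}. A \emph{legal move} takes a particle to an adjacent hole. Each edge carries an independent Poisson clock of rate $1$. When a clock rings, the legal move across that edge is made if there is one, and otherwise nothing happens. This is the \emph{labeled exclusion process} $(\sigma_t)_{t\geq0}$. It is reversible with respect to the uniform measure $\pi$, and it is irreducible for large $L$ by Lemma~\ref{lem:move}.

Partition $[N]$ into color classes, and record only the color of the particle at each occupied site. The resulting Markov chain is the \emph{colored exclusion process}.

Let $D=D(\rho,d)$ be the \emph{self-diffusion coefficient} of the exclusion process on $\ZZ^d$ at density $\rho$. It is normalized so that each coordinate of a tagged particle in equilibrium has variance asymptotic to $2Dt$. One has $0<D\leq1-\rho$, and $D$ is given by the variational formula \eqref{eq:D} below \cite{KV,Spohn}. Put
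\[
\gamma=4\pi^2D\qquad\text{and}\qquad t_L=\frac{dL^2\log L}{2\gamma}.
\]

\begin{maintheorem}\label{thm:main}
For every $d\geq2$ and $\rho\in(0,1)$, the labeled exclusion process has cutoff at time
\[
t_L=\frac{d\,L^2\log L}{8\pi^2D}.
\]
The colored exclusion process has cutoff at the same time, provided that there is a fixed $\delta_0>0$ such that no color class has more than $(1-\delta_0)N$ elements.
\end{maintheorem}

The unlabeled process mixes at time $Dt_L$ (see Theorem~\ref{thm:HKS}). Thus, the labels delay mixing by exactly the factor $1/D\geq1/(1-\rho)$, and two colors cause the whole delay. The restriction $d\geq2$ is necessary, since particles on a cycle keep their cyclic order.

\subsection{Related Work}
For unlabeled exclusion, Morris \cite{MorrisExclusion} found the order of the mixing time on tori, and Lacoin \cite{Lacoin} proved cutoff on the cycle. Cutoff in higher dimensions was obtained recently by Chen \cite{Chen} and by Hermon, Kozma, and Salez \cite{HKS}. The labeled chain that appears in \cite{MorrisExclusion,Oliveira,Defant} is the \emph{interchange process}, in which adjacent particles do trade places. There each particle performs a simple random walk, which supplies exact eigenfunctions and an exact one-particle predictor. Neither is available for our chain.

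Quastel \cite{Quastel} proved the hydrodynamic limit of the colored exclusion process, one of the first examples of a \emph{nongradient} system. Quastel, Rezakhanlou, and Varadhan \cite{QRV} studied the large deviations of the labeled trajectories, and Nagahata and Sasada \cite{NS} estimated the spectral gap for several species. The hydrodynamic results concern times of order $L^2$ and macroscopic deviations from equilibrium. For cutoff, a deviation must be followed for a time of order $L^2\log L$, until it is as small as the equilibrium noise. The puzzle with a single hole was analyzed by Morris and Raymer \cite{MR} and by Chu and Hough \cite{CH}. We know of no earlier cutoff result for the labeled or the two-color process at any density in $(0,1)$.

Several ideas below are borrowed. From Defant \cite{Defant} we take the main scheme: expose the labels in a random order, condition on the trajectories of the exposed labels, bound the squared error in predicting the next label, and finish with an entropy inequality. Conditioning on other particles' trajectories goes back to \cite{MorrisExclusion}, and isolating fair random transpositions inside a shuffle is an idea of Morris \cite{MorrisThorp}. Section~\ref{sec:corrector} proves a tagged-particle version of Varadhan's lemma on closed forms \cite{Varadhan}. Related approximation results appear in \cite{Quastel,LOV}, and the averaged truncation that we use comes from \cite{GGM}. The time-reversal argument in Section~\ref{sec:tracking} is an exponential form of that of Lyons and Zheng \cite{LZ}.

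\subsection{Proof Strategy and Outline}
Two particles on opposite corners of an otherwise empty unit square can either go around each other or step out and return. The occupied set ends up the same in both cases. We call such an event a \emph{switch}. If we reveal everything except the outcomes of switches between unexposed particles, then the conditional law of an unexposed particle evolves by transport and pairwise averaging.

We show that this conditional law approaches uniformity at the rate $\gamma/L^2$. A crude estimate, which loses a factor $L^{o(1)}$, confines it to $L^{o(1)}$ Fourier modes at most times. A sharp estimate, uniform over those modes, shows that they follow the heat equation with diffusivity $D$. The argument needs a positive density of unexposed labels, so we stop exposing when $\theta N$ labels remain. Their entropy is removed in an additional time $O(\theta L^2\log L)$, and $\theta$ can be arbitrarily small.

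Section~\ref{sec:prelim} contains preliminary estimates, and Section~\ref{sec:exposure} sets up the exposure argument. The crude estimate is proved in Section~\ref{sec:smoothing} and the sharp one in Sections~\ref{sec:corrector} and~\ref{sec:tracking}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:finish} and pose some questions in Section~\ref{sec:future}.

\section{Preliminary Estimates}\label{sec:prelim}

Throughout, $L$ is large. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $d$ and $\rho$. Distances are $\ell^\infty$ distances, denoted by $|x-y|$. An event holds \emph{with overwhelming probability} if its complement has probability $O(L^{-K})$ for every $K$, uniformly in the times and initial laws under consideration. We freely intersect polynomially many such events. Set
\[
R=\lceil(\log L)^{3/4}\rceil\qquad\text{and}\qquad J=\lceil\exp((\log L)^{4/5})\rceil.
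\]
These scales satisfy
\begin{equation}\label{eq:scales}
R^d/\log L\to\infty,\qquad R\log R=o(\log J),\qquad J=L^{o(1)}.
\end{equation}
The first relation uses $d\geq2$.

Write $H(\cdot\mid\cdot)$ for relative entropy and $\Ent(f)=\E[f\log f]-\E[f]\log\E[f]$. The Dirichlet form of our chain is
\[
\cD(g)=\frac12\E_\pi\sum_{\sigma'}\bigl(g(\sigma')-g(\sigma)\bigr)^2,
\]
where $\sigma'$ ranges over the states one legal move from $\sigma$. If $\alpha_t$ is the law of the chain at time $t$, then the standard entropy production bound is
\begin{equation}\label{eq:production}
\frac{\mathrm d}{\mathrm dt}H(\alpha_t\mid\pi)\leq-4\cD\bigl(\sqrt{\mathrm d\alpha_t/\mathrm d\pi}\bigr).
\end{equation}
We use the Bernoulli--Laplace inequality of Lee and Yau \cite[Theorem~5]{LY}. If $S$ is a uniformly random $k$-element subset of $[n]$ and $k/n$ is bounded away from $0$ and $1$, then
\begin{equation}\label{eq:BL}
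\Ent(g(S)^2)\leq\frac Cn\,\E\sum_{a\in S,\ b\notin S}\bigl(g(S\setminus\{a\}\cup\{b\})-g(S)\bigr)^2,
\end{equation}
where $C$ depends only on the bounds on $k/n$.

\subsection{Moving Two Particles}
A \emph{plaquette} is a set of four sites $p_1=x$, $p_2=x+\mathbf e_1$, $p_3=x+\mathbf e_1+\mathbf e_2$, $p_4=x+\mathbf e_2$. Number its edges $p_1p_2$, $p_2p_3$, $p_3p_4$, $p_4p_1$ by $1,2,3,4$. It is \emph{ready} if $p_1,p_3$ are occupied and $p_2,p_4$ are holes. Let $\nabla_{x,y}g$ be the change in $g$ caused by exchanging the contents of $x$ and $y$.

\begin{lemma}\label{lem:move}
Let $x,y,w,w'$ be distinct sites within distance $r$ of $x$. Let $E_z$ be the event that $x+z,y+z$ are occupied and $w+z,w'+z$ are holes. On $E_0$, a sequence of at most $Cr$ legal moves brings the particles at $x$ and $y$ into a common ready plaquette. Moreover, every function $g$ satisfies
\[
\sum_{z\in\TT}\E_\pi\bigl[\1_{E_z}(\nabla_{x+z,y+z}g)^2\bigr]\leq Cr^2\cD(g).
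\]
\end{lemma}

\begin{proof}
We first show that if a cube of side $3$ contains two holes, then any rearrangement of its contents can be achieved by at most $C$ legal moves inside it. Consider distinct tiles and one blank on a $2$-connected bipartite graph that is not a cycle. By a theorem of R.~Wilson \cite{RWilson}, the arrangements form two communicating classes, distinguished by the product of the sign of the arrangement and the side of the bipartition containing the blank. Regard one hole as the blank and the other holes as dummy tiles. If two holes lie on the same side, exchanging their roles changes the class without moving any particle. Hence, all arrangements with two holes on the same side communicate. Any other arrangement has exactly two holes and is one move away from such an arrangement.

Now mark the two given particles and the two given holes. Move the first marked hole along a shortest path until it is adjacent to the second. Each step is either a legal move or an exchange of two holes. The marked holes now lie in a cube of side $3$. We can translate this cube by one unit after rearranging its contents so that the marked objects inside it lie in the overlap of the old and new cubes. Translate it until it contains one marked particle, and then carry that particle along until the cube contains the other. Finally, arrange the four marked objects as a ready plaquette. This proves the first claim.

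Exchange the two marked particles, and undo the preceding operations in reverse order. This writes the transposition of $x$ and $y$ as a product of $M\leq Cr$ permutations $\varrho_1,\ldots,\varrho_M$ of the sites, depending only on $x,y,w,w'$. Each $\varrho_k$ is supported in a cube $Q_k$ of side $3$. On $E_0$, it is realized by at most $C$ legal moves in $Q_k$, which may be chosen to depend only on the current pattern of holes in $Q_k$. Permutations of the sites preserve $\pi$. Therefore, the Cauchy--Schwarz inequality bounds $\E_\pi[\1_{E_z}(\nabla_{x+z,y+z}g)^2]$ by $CM$ times the sum over $k$ of the part of $\cD(g)$ coming from edges in $Q_k+z$. Summing over $z$ gives $CM^2\cD(g)$.
\end{proof}

\subsection{The Occupied Set}
Let $\eta_t\in\{0,1\}^\TT$ be the indicator of the occupied set. This is the simple exclusion process. Its stationary law $\nu$ is uniform on configurations with $N$ particles. We quote the following result in our normalization of time.

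\begin{theorem}[{\cite[Corollary~1]{HKS}}]\label{thm:HKS}
The process $(\eta_t)$ has cutoff at time $dL^2\log L/(8\pi^2)$.
\end{theorem}

Fix $\beta\in(0,1)$. An initial law is \emph{$\beta$-warm} if it has the following two properties.
\begin{enumerate}
\item[(W1)] The law of $\eta_0$ has density at most $\exp(L^{d-\beta})$ with respect to $\nu$.
\item[(W2)] At each fixed time $t\geq0$, with overwhelming probability, every cube of side $R$ contains at least $\rho R^d/2$ particles and at least $(1-\rho)R^d/2$ holes.
\end{enumerate}
Property (W1) is inherited by the law of $\eta_t$ for every $t$. By \eqref{eq:scales} and Hoeffding's inequality for sampling without replacement, any law with $\eta_0\sim\nu$ is $\beta$-warm.

\begin{lemma}\label{lem:warm}
For each $\delta>0$, there is a $\beta>0$ with the following property. Start from any state, and let $t_0=\delta L^2\log L$. After conditioning on an event of probability $1-o(1)$ determined by $\eta_{t_0}$, the law at time $t_0$ is $\beta$-warm.
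\end{lemma}

\begin{proof}
Apply \eqref{eq:BL} to the occupied set, and write each transposition of sites as a product of $O(L)$ adjacent transpositions in a translation-covariant way. This gives $\Ent_\nu(g^2)\leq CL^2\cD(g)$ for functions of $\eta$. By \eqref{eq:production}, the density $f$ of $\eta_{t_0}$ has entropy at most $CL^{d-c\delta}$. Markov's inequality shows that $\log f(\eta_{t_0})\leq L^{d-c\delta/2}$ with probability $1-o(1)$. Conditioning on this event gives (W1).

For a deterministic initial state, Liggett's inequality \cite[Proposition~VIII.1.7]{Liggett} states that $\E\prod_{x\in B}\eta_t(x)\leq\prod_{x\in B}\E\eta_t(x)$ for every set $B$. The same holds for $1-\eta_t$. Expanding the exponential shows that the Chernoff upper-tail bounds for independent variables apply to the numbers of particles and of holes in a cube. Since $\E\eta_t(x)$ solves the discrete heat equation, it tends to $\rho$ uniformly in $x$ and $t\geq t_0$. Now (W2) follows from \eqref{eq:scales}, and the conditioning at most doubles probabilities.
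\end{proof}

Let $e_k(x)=\exp(2\pi\mathrm i\,k\cdot x/L)$, and let $\tau_x\eta=\eta(x+\cdot)$.

\begin{lemma}\label{lem:averages}
Let $q$ be a function of $\eta$ that is bounded by $L^{o(1)}$ and depends only on sites within distance $L^{o(1)}$ of the origin. Let $\bar q$ be its mean under the Bernoulli product measure of density $N/L^d$. From a $\beta$-warm law, with overwhelming probability,
\[
\Bigl|L^{-d}\sum_{x\in\TT}e_k(x)\bigl(q(\tau_x\eta_t)-\bar q\bigr)\Bigr|\leq L^{-\beta/4}\qquad\text{for all $k$ and all $t\leq L^3$.}
\]
\end{lemma}

\begin{proof}
Changing one site changes the average by at most $L^{-d+o(1)}$. By the bounded differences inequality, the set of configurations violating the bound for some $k$ has Bernoulli measure at most $\exp(-L^{d-\beta/2-o(1)})$. Its $\nu$-measure is at most $L^d+1$ times larger. The stationary process makes at most $dL^{d+3}$ jumps on average before time $L^3$, so a bound of the same form holds for the probability that it ever visits this set. By (W1), passing to our initial law costs a factor of at most $\exp(L^{d-\beta})$.
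\end{proof}

\section{Random Exposure and Hidden Switches}\label{sec:exposure}

Fix $\theta\in(0,1)$. Let $A$ be a uniformly random $m$-element set of labels, independent of the process, where $\theta N\leq m\leq N$. Following \cite{Defant}, call the particles with labels in $A$ \emph{red} and the others \emph{black}. Let $\cR=\sigma(A)$ be the set of red sites.

A colored configuration is \emph{balanced} if every cube of side $R$ contains at least $(1-\rho)R^d/2$ holes and between $\rho mR^d/(4N)$ and $2mR^d/N$ red sites. Given $\sigma_t$, the red set is a uniform $m$-element subset of the occupied set. Hence, from a warm law, the configuration at each fixed time is balanced with overwhelming probability.

\subsection{The Last Labels}
Let $\cF_A$ be generated by $\eta$ and the positions of the black particles. For a law $\alpha$ of $\sigma$, let $H_A(\alpha)$ be the relative entropy of $\alpha$ with respect to $\pi$ after both are restricted to $\cF_A$. The variables generating $\cF_A$ form a Markov chain, so $H_A$ is nonincreasing along the process.

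\begin{lemma}\label{lem:last}
Let $m=\lceil\theta N\rceil$, and let $g=\sqrt{\mathrm d\alpha/\mathrm d\pi}$. For all $L$ large enough in terms of $\theta$,
\[
H(\alpha\mid\pi)\leq\E_A[H_A(\alpha)]+C\theta L^2\cD(g)+N\log N\cdot\Prob(\text{not balanced}).
\]
The probability refers to independent $\sigma\sim\alpha$ and $A$. The constant $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
By the chain rule, $H(\alpha\mid\pi)=H_A(\alpha)+\E_\pi[\Ent(g^2\mid\cF_A)]$. On each fiber of $\cF_A$, the measure $\pi$ arranges the red labels uniformly on $\cR$. The entropy on a fiber is at most $\E_\pi[g^2\mid\cF_A]\log m!$, so the unbalanced fibers contribute at most the last term.

On a balanced fiber, we use a version of the recursion in \cite[Lemma~2.1]{Defant}. Starting from $[0,L)^d$, repeatedly bisect a longest side of each box, as evenly as possible, until all sides are shorter than $4R$. Each box $B$ in the resulting tree has bounded aspect ratio and sides at least $R$. Therefore, its number $m_B$ of red sites lies between $c\theta|B|$ and $C\theta|B|$.

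Suppose the set of labels in $B$ is given, and condition further on which of them lie in the first child of $B$. The arrangements in the two children are then independent, so their entropies tensorize. To the remaining entropy, apply \eqref{eq:BL} for the square root of the conditional mean of $g^2$. Exchanging two labels maps one conditional law to another. By the triangle inequality in $L^2$, this remaining entropy is at most
\[
\frac C{m_B}\sum_{x,y\in\cR\cap B}\E[(\nabla_{x,y}g)^2],
\]
where the expectation is over the arrangements in $B$. In each leaf, continue the recursion by splitting the red sites into two nearly equal sets in any way. Summing the coefficient of each pair over the tree gives
\[
\Ent(g^2\mid\cF_A)\leq C\sum_{\substack{x,y\in\cR\\x\neq y}}\Bigl(\frac1{\theta|x-y|^d}+\1_{\{|x-y|\leq4R\}}\Bigr)\E_\pi[(\nabla_{x,y}g)^2\mid\cF_A].
\]

Now average over $A$. Two given particles are both red with probability at most $4\theta^2$. In a balanced configuration, a fraction at least $c$ of the pairs of sites within distance $R$ of $x$ consist of two holes. Averaging Lemma~\ref{lem:move} over these pairs bounds the contribution of the balanced fibers by
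\[
C\sum_{z\neq0}\bigl(\theta|z|^{-d}+\1_{\{|z|\leq4R\}}\bigr)(|z|+R)^2\,\cD(g)\leq C\theta L^2\cD(g).\qedhere
\]
\end{proof}

\subsection{Conditioning on Revealed Trajectories}
Let $n\geq0$ be an integer. A plaquette is a \emph{switch in step $n$} if it is ready at time $n+\frac12$ and the following holds during $[n+\frac12,n+1]$. Among the edges with an endpoint in the plaquette, only its own four edges ring, and in chronological order they spell one of the words
\[
11223344\qquad\text{or}\qquad13241111.
\]
The first word returns both particles to their starting sites, and the second exchanges them. A switch is \emph{red} if both of its particles are red.

Let $a\colon A\to\mathbb R$ have sum $0$, with $(A,a)$ independent of the process. Let $\cG_n$ be generated by $\sigma_0$, $A$, $a$, and all clock data in $[0,n]$ except the choice of word at each red switch. This sigma-algebra determines the black trajectories and the red set $\cR_n$. For $x\in\cR_n$, define
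\[
v_n(x)=\E\bigl[a(\sigma_n^{-1}(x))\mid\cG_n\bigr].
\]
For functions on a red set $\cR$, we use the inner product $\langle v,w\rangle=\frac1m\sum_{x\in\cR}v(x)\overline{w(x)}$ and its norm $\|\cdot\|$.

\begin{lemma}\label{lem:coins}
Given $\cG_n$, the words at the red switches before time $n$ are independent and uniform. The function $v_{n+1}$ is obtained from $v_n$ by carrying each value along with its particle and averaging the two values at each red switch in step $n$. Consequently, $\langle v_n,1\rangle=0$ and
\begin{equation}\label{eq:loss}
\|v_n\|^2-\|v_{n+1}\|^2=\frac1{2m}\sum_{\{x,y\}}(v_n(x)-v_n(y))^2.
\end{equation}
The sum is over the pairs of red sites whose particles meet in a switch in step $n$.
\end{lemma}

\begin{proof}
The two words have the same length. Replacing one by the other, while keeping the ringing times, therefore preserves the law of the clocks. Both words use all four edges, so no other plaquette that shares a vertex with a switch is itself a switch, before or after the replacement. Thus, the switches in one step are disjoint, and the replacement does not alter which plaquettes are switches. At a red switch, it also leaves the black trajectories and the red set at time $n+1$ unchanged. Hence, it preserves all of the revealed data. This proves the first claim, and the others follow from it.
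\end{proof}

If $i\in A$ and $a=m\1_{\{i\}}-1$, then $(1+v_n)/m$ is the conditional law of $\sigma_n(i)$ given $\cG_n$. In this case, $(1+\E\|v_n\|^2)/m$ is the probability that two conditionally independent copies of particle $i$ coincide, which is the analogue of the two-copy quantity in \cite{Defant}. Write $v_n^{(m)}$ for this function when $i$ is uniform in $A$.

\begin{proposition}\label{prop:exposure}
Let $\alpha_n$ be the law of $\sigma_n$, and let $A$ be uniform of size $\lceil\theta N\rceil$. Then
\[
\E_A[H_A(\alpha_n)]-H(\mathrm{Law}(\eta_n)\mid\nu)\leq\sum_{\lceil\theta N\rceil<m\leq N}\E\|v_n^{(m)}\|^2.
\]
\end{proposition}

\begin{proof}
Reveal $\eta_n$, and then reveal the positions of the labels in a uniformly random order until $\lceil\theta N\rceil$ labels remain. By the chain rule, the left-hand side is a sum over $m$. The $m$-th term is the expected relative entropy of the conditional law of the next position with respect to the uniform law on the $m$ remaining occupied sites. By convexity, conditioning further on $\cG_n$ can only increase this term. The relative entropy of $(1+v_n^{(m)})/m$ is at most its chi-square divergence, which is $\|v_n^{(m)}\|^2$.
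\end{proof}

\section{A Smoothing Estimate}\label{sec:smoothing}

In this section and in Section~\ref{sec:tracking}, the initial law is $\beta$-warm, and $\theta$ and $\eps\in(0,1)$ are fixed. All estimates are uniform in $m\geq\theta N$ and in $a$. Let $\cK=\{k\in\ZZ^d:|k|\leq J\}$, and define
\[
\hat v_n=\bigl(\langle v_n,e_k\rangle\bigr)_{k\in\cK}.
\]
We write $|\hat v_n|_2$ for the Euclidean norm of this vector. Its coordinate at $k=0$ vanishes.

Call a time $n$ \emph{regular} if the configuration is balanced and $|\frac1m\sum_{x\in\cR_n}e_k(x)|\leq L^{-\beta/5}$ whenever $0<|k|\leq2J$. By Lemma~\ref{lem:averages} and Hoeffding's inequality for the choice of $A$, all integer times up to $L^3$ are regular with overwhelming probability. At a regular time, the Gram matrix of $(e_k)_{k\in\cK}$ on $\cR_n$ is within $o(1)$ of the identity in operator norm. If $\Pi_n$ is the orthogonal projection onto the span of these functions, then
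\begin{equation}\label{eq:gram}
|\hat v_n|_2=(1+o(1))\|\Pi_nv_n\|.
\end{equation}

Call $n$ \emph{rough} if $|\hat v_n|_2^2<(1-\eps)\|v_n\|^2$. Let $r_n$ be the number of rough times in $[0,n)$, and let $\tau$ be the first $n$ with $r_n\geq\eps L^2$.

\begin{proposition}\label{prop:smoothing}
With overwhelming probability, either $\tau>L^3$ or $\|v_\tau\|\leq L^{-2d}\|v_0\|$.
\end{proposition}

\begin{proof}
Suppose $n$ is regular, and let $x,y\in\cR_n$ satisfy $0<|x-y|\leq3R$. There are two holes within distance $R$ of $x$. By Lemma~\ref{lem:move}, some sequence of $h\leq CR$ legal moves brings the particles at $x$ and $y$ into a ready plaquette. These moves and the plaquette involve at most $CR$ sites. With probability at least $e^{-CR}2^{-h}/h!$, the edges touching those sites ring in exactly the prescribed sequence during $[n,n+\frac12]$. The plaquette is then a switch with probability at least $c$. Thus, \eqref{eq:loss} gives
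\begin{equation}\label{eq:dissipation}
\E\bigl[\|v_n\|^2-\|v_{n+1}\|^2\mid\cG_n\bigr]\geq e^{-CR\log R}\,\mathcal Q,\qquad
\mathcal Q=\frac1m\sum_{\substack{x,y\in\cR_n\\|x-y|\leq3R}}(v_n(x)-v_n(y))^2.
\end{equation}

Extend $v_n$ to a function $\tilde v$ on $\TT$ by giving each site the value at a nearest red site. The red sites assigned to the endpoints of an edge are within distance $3R$, and each pair of red sites arises from at most $CR^d$ edges. Hence, the sum of the squared differences of $\tilde v$ across edges is at most $CR^dm\mathcal Q$. If $w$ is the part of the Fourier expansion of $\tilde v$ with frequencies in $\cK$, then Parseval's identity yields
\[
\|v_n-\Pi_nv_n\|^2\leq\frac1m\sum_{z\in\TT}|\tilde v(z)-w(z)|^2\leq C(L/J)^2R^d\mathcal Q.
\]
If $n$ is also rough, then the left-hand side is at least $\eps\|v_n\|^2/2$ by \eqref{eq:gram}. Combining this with \eqref{eq:dissipation} and \eqref{eq:scales}, we obtain
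\[
\E[\|v_{n+1}\|^2\mid\cG_n]\leq(1-J/L^2)\|v_n\|^2.
\]
At all other times, $\|v_{n+1}\|\leq\|v_n\|$. Therefore, $(1-J/L^2)^{-r_n}\|v_n\|^2$, stopped at the first irregular time $\zeta$, is a supermartingale. Optional stopping and Markov's inequality give
\[
\Prob\bigl(\tau\leq\min(\zeta,L^3)\text{ and }\|v_\tau\|>L^{-2d}\|v_0\|\bigr)\leq L^{4d}e^{-\eps J}.
\]
Since $J/\log L\to\infty$ and $\zeta>L^3$ with overwhelming probability, the proposition follows.
\end{proof}

\section{A Local Corrector}\label{sec:corrector}

This section concerns the environment seen from one particle on $\ZZ^d$. Let $\mu$ be the Bernoulli product measure of density $\rho$ on configurations $\xi\in\{0,1\}^{\ZZ^d\setminus\{0\}}$. There are two kinds of moves $s$, each with a displacement $z_s$.
\begin{itemize}
\item An edge $b$ that avoids the origin acts by exchanging the values at its endpoints. It is \emph{allowed} if those values differ. We put $z_b=0$ and $\bar b=b$.
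\item A unit vector $e$ acts by $(e\xi)_y=\xi_{y+e}$ for $y\neq-e$ and $(e\xi)_{-e}=\xi_e$. It is \emph{allowed} if $\xi_e=0$, in which case it describes a jump of the particle. We put $z_e=e$ and $\bar e=-e$.
\end{itemize}
Each move permutes the coordinates and has inverse $\bar s$. Let $c_s(\xi)$ be the indicator that $s$ is allowed.

A \emph{flow} is a family $F=(F_s)$ of functions such that $F_s=0$ where $c_s=0$ and $F_{\bar s}(s\xi)=-F_s(\xi)$. The flows of finite norm form a Hilbert space with inner product $(F,F')=\frac12\sum_s\E_\mu[F_sF'_s]$. A function is \emph{local} if it depends on finitely many sites. A flow is \emph{local} if it has finitely many nonzero components, all local. Such flows are dense. For a local function $u$ and a local flow $F$, define
\[
(\nabla u)_s(\xi)=c_s(\xi)\bigl(u(s\xi)-u(\xi)\bigr)\qquad\text{and}\qquad\dv F=\sum_sF_s.
\]
Then $(F,\nabla u)=-\E_\mu[u\dv F]$. Let $X^j$ be the flow with components $c_sz_s^j$. The variational formula for the self-diffusion coefficient \cite{Spohn} reads
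\begin{equation}\label{eq:D}
D=\inf_{u\text{ local}}\|X^1+\nabla u\|^2.
\end{equation}

\begin{lemma}\label{lem:closed}
If a flow $\omega$ is orthogonal to every local flow with zero divergence, then it lies in the closure of the gradients of local functions.
\end{lemma}

\begin{proof}
Let $B_r=\{y\in\ZZ^d:0<|y|\leq r\}$, and let $\cF_r$ be generated by the sites in $B_r$. Fix a large $n$. Let $\mathcal C$ be the space of $\cF_{3n}$-measurable functions with conditional mean $0$ given the number of particles in $B_{3n}$.

The exclusion process on $B_{3n}$ has the same spectral gap as the random walk there \cite{CLR}, and this gap is at least $c/n^2$ because $d\geq2$. Solving the Poisson equation for that process gives a linear map $h\mapsto F_h$ from $\mathcal C$ to local flows, with $\dv F_h=h$ and $\|F_h\|\leq Cn\|h\|_2$. Hence, there is a $U\in\mathcal C$ such that
\[
(F_h,\omega)=-\E_\mu[hU]\quad\text{for all }h\in\mathcal C,\qquad\|U\|_2\leq Cn\|\omega\|.
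\]
Suppose $F$ is a local flow that involves only edges and sites in $B_{3n-1}$. By antisymmetry, $\dv F$ is a sum of differences between an $\cF_{3n}$-measurable function and a copy of it with permuted coordinates, so $\dv F\in\mathcal C$. Since $F-F_{\dv F}$ has zero divergence,
\begin{equation}\label{eq:represent}
(F,\omega)=-\E_\mu[U\dv F]=(F,\nabla U).
\end{equation}
In particular, $(\nabla U)_s$ and $\omega_s$ have the same conditional expectation given $\cF_{2n+1}$ whenever $s$ is a unit vector or an edge in $B_{2n+1}$.

Define $\mathsf A=\frac1n\sum_{r=n+1}^{2n}\E_\mu[\,\cdot\mid\cF_r]$ and $u_n=\mathsf AU$. We claim that $\|\nabla u_n\|\leq C\|\omega\|$. Use the orthonormal basis $\chi_S=\prod_{y\in S}(\xi_y-\rho)/\sqrt{\rho(1-\rho)}$. We have $\mathsf A\chi_S=\varphi(S)\chi_S$, where $\varphi(S)\in[0,1]$ is a $(1/n)$-Lipschitz function of the radius $\max_{y\in S}|y|$.

First consider edges. Only those in $B_{2n+1}$ contribute. Write $\E_\mu[U\mid\cF_{2n+1}]=\sum_St(S)\chi_S$, and let $bS$ be the image of $S$ under the transposition $b$. Then
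\[
\sum_b\|(\nabla u_n)_b\|_2^2=\sum_{b\subset B_{2n+1}}\sum_S\bigl(\varphi(bS)t(bS)-\varphi(S)t(S)\bigr)^2.
\]
If $bS$ has smaller radius than $S$, then $S$ has a unique point at maximal distance from the origin, and $b$ contains that point. For a given $S$, this happens for at most $2d$ edges. Charging each change of $\varphi$ to the set of larger radius, we bound the last display by
\[
2\sum_{b\subset B_{2n+1}}\sum_S(t(bS)-t(S))^2+\frac C{n^2}\sum_St(S)^2\leq2\sum_b\|\omega_b\|_2^2+\frac C{n^2}\|U\|_2^2\leq C\|\omega\|^2.
\]

Next consider a unit vector $e$. Composition with $e$ permutes the basis and changes each radius by at most $1$. Thus, $\|(\mathsf AU)\circ e-\mathsf A(U\circ e)\|_2\leq\|U\|_2/n$. Also, $\mathsf A$ commutes with multiplication by $1-\xi_e$. It follows that $(\nabla u_n)_e$ is within $\|U\|_2/n$ of $\mathsf A(\nabla U)_e=\mathsf A\omega_e$ in $L^2(\mu)$. This proves the claim.

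For a fixed local flow $F$ and large $n$, we have $\mathsf A\dv F=\dv F$, so \eqref{eq:represent} gives $(F,\nabla u_n)=(F,\omega)$. The bounded sequence $\nabla u_n$ therefore converges weakly to $\omega$. A subspace has the same closure in the weak and norm topologies.
\end{proof}

\begin{proposition}\label{prop:corrector}
For each $\kappa>0$ and $j\in[d]$, there are a local function $u^j$ and local flows $Z^j,F^j$ such that
\[
X^j+\nabla u^j=Z^j+F^j,\qquad\dv Z^j=0,\qquad\|F^j\|\leq2\kappa,\qquad|(X^k,Z^j)-D\delta_{jk}|\leq\kappa\quad(k\in[d]).
\]
\end{proposition}

\begin{proof}
Let $X_*^j$ be the projection of $X^j$ onto the orthogonal complement of the gradients. By \eqref{eq:D} and the lattice symmetries, $(X^k,X_*^j)=(X_*^k,X_*^j)=D\delta_{jk}$. Choose $u^j$ with $\|X^j+\nabla u^j-X_*^j\|\leq\kappa$. Taking orthogonal complements in Lemma~\ref{lem:closed} gives a local flow $Z^j$ with zero divergence and $\|Z^j-X_*^j\|\leq\kappa$. Define $F^j$ by the first identity, and use $\|X^k\|\leq1$.
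\end{proof}

\section{Evolution of the Low Modes}\label{sec:tracking}

Let $P_t$ multiply the $k$-th coordinate of a vector indexed by $\cK$ by $\exp(-\gamma|k|_2^2\,t/L^2)$.

\begin{proposition}\label{prop:tracking}
With overwhelming probability, all integers $0\leq n\leq n'\leq L^3$ with $n'-n\leq2L^2$ satisfy
\[
|\hat v_{n'}-P_{n'-n}\hat v_n|_2\leq\eps\|v_n\|.
\]
\end{proposition}

The error here does not grow with the number of modes. We first record the time-reversal inequality that makes this possible. Below, $\sum_{\sigma'}$ is a sum over the states one legal move from the current state $\sigma_t$.

\begin{lemma}\label{lem:reversal}
Let $G_t(\sigma,\sigma')=-G_t(\sigma',\sigma)$ be deterministic, continuous in $t$, and bounded by $1$ in absolute value. For the process started from $\pi$,
\[
\E\exp\Bigl(\int_0^T\sum_{\sigma'}\bigl(G_t(\sigma_t,\sigma')-G_t(\sigma_t,\sigma')^2\bigr)\,\mathrm dt\Bigr)\leq1.
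\]
\end{lemma}

\begin{proof}
Let $S$ be the sum of $G_t(\sigma_{t-},\sigma_t)$ over the jumps in $[0,T]$, and let $W=\int_0^T\sum_{\sigma'}(e^{-G_t(\sigma_t,\sigma')}-1)\,\mathrm dt$. The exponential martingale gives $\E e^{-S-W}=1$. The reversed process has the same law, and applying the same identity to it with $G_{T-t}$ gives $\E e^{S-W}=1$. By the Cauchy--Schwarz inequality, $\E e^{-W}\leq1$. Finally, $1-e^{-x}\geq x-x^2$ for $|x|\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tracking}]
It suffices to treat one pair $n,n'$. Put $T=n'-n$, and measure time from $n$. Let $x_i(t)$ be the position of particle $i$ and $\xi_i(t)$ the environment seen from it. Apply Proposition~\ref{prop:corrector} with a small $\kappa$, to be chosen at the end. The constants $C$ below do not depend on $\kappa$; such dependence is absorbed into the terms $o(1)$ and $L^{o(1)}$.

\smallskip
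\emph{Step 1: An approximate martingale for each particle.}
Define the local functions
\[
Q^{jk}(\xi)=\frac12\sum_sz_s^k\Bigl(Z_s^j(\xi)+c_s(\xi)\bigl(u^j(s\xi)+u^j(\xi)\bigr)\Bigr),
\]
and let $\bar Q^{jk}$ be their means under the Bernoulli measure of density $N/L^d$. The terms containing $u^j$ have total mean $0$ because $z_{\bar s}=-z_s$. Hence, $\bar Q^{jk}=(X^k,Z^j)+o(1)$, and $\bar Q$ is within $C\kappa$ of $DI$.

Let $\ell=J^4$. Choose $r_0$ so that each $Q^{jk}$ is $\cF_{r_0}$-measurable, and let $\widetilde Q^{jk}$ be the average of $Q^{jk}(\xi_{y+\cdot})-\bar Q^{jk}$ over $2r_0<|y|\leq\ell$. This function is bounded and centered, with variance $O(\ell^{-d})$. A product of $O(\ell)$ transpositions across edges of $B_{2\ell}$ carries $B_{r_0}$ onto its translate by $y$. Thus, $Q^{jk}(\xi)-Q^{jk}(\xi_{y+\cdot})$ telescopes into $O(\ell)$ terms of the form $h(b\xi)-h(\xi)$ with $h$ bounded. Each such term is the divergence of a flow supported on the edge $b$. Averaging over $y$ gives
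\begin{equation}\label{eq:second}
Q^{jk}-\bar Q^{jk}=\dv F^{jk}+\widetilde Q^{jk},
\end{equation}
where $F^{jk}$ is a flow supported on edges of $B_{2\ell}$, depends only on sites in $B_{2\ell}$, and satisfies $\sum_s|F_s^{jk}|=O(\ell)$.

Let $\psi$ be a real trigonometric polynomial on $\mathbb R^d/L\ZZ^d$ with frequencies in $\cK$ and mean square $1$. Let $\psi_t$ solve
\[
\partial_t\psi_t+\sum_{j,k}\bar Q^{jk}\partial_{jk}\psi_t=0,\qquad\psi_T=\psi.
\]
For $p\leq3$, its spatial derivatives of order $p$ are $O(J^{d/2+p}L^{-p})$. Writing $\|\cdot\|_2$ for the root mean square on the torus, the energy identity gives
\begin{equation}\label{eq:energy}
\int_0^T\|\nabla\psi_t\|_2^2\,\mathrm dt\leq C.
\end{equation}
Define
\[
\Psi_t(x,\xi)=\psi_t(x)+\sum_j\partial_j\psi_t(x)u^j(\xi)
\]
and
\[
\Phi_{t,s}(x,\xi)=\sum_j\partial_j\psi_t(x+z_s/2)F_s^j(\xi)+\sum_{j,k}\partial_{jk}\psi_t(x)F_s^{jk}(\xi).
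\]
The quantity $\Phi_{t,s}$ changes sign when a move is reversed. For an allowed move, Taylor expansion gives
\begin{align*}
\Psi_t(x+z_s,s\xi)-\Psi_t(x,\xi)={}&\sum_j\partial_j\psi_t(x+z_s/2)(X^j+\nabla u^j)_s(\xi)\\
&+\frac12\sum_{j,k}\partial_{jk}\psi_t(x)z_s^k\bigl(u^j(s\xi)+u^j(\xi)\bigr)+O(L^{-3+o(1)}).
\end{align*}
Only boundedly many moves contribute. Substitute $X^j+\nabla u^j=Z^j+F^j$, sum over $s$, and use $\dv Z^j=0$ and \eqref{eq:second}. We find that the drift of $\Psi_t(x_i(t),\xi_i(t))$ is
\[
\sum_s\Phi_{t,s}+\sum_{j,k}\partial_{jk}\psi_t\,\widetilde Q^{jk}+O(L^{-3+o(1)}).
\]
Dynkin's formula now yields
\begin{equation}\label{eq:dynkin}
\psi(x_i(T))-\psi_0(x_i(0))=M_i+I_i+E_i.
\end{equation}
Here $M_i$ is the terminal value of the martingale associated with $\Psi$, and
\[
I_i=\int_0^T\sum_s\Phi_{t,s}(x_i,\xi_i)\,\mathrm dt,\qquad E_i=\int_0^T\sum_{j,k}\partial_{jk}\psi_t(x_i)\widetilde Q^{jk}(\xi_i)\,\mathrm dt+O(L^{-1+o(1)}).
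\]
All three terms are linear in $\psi$.

\smallskip
\emph{Step 2: Bounds that hold uniformly in $\psi$.}
The estimates in this step hold with overwhelming probability, simultaneously for all $\psi$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:averages},
\begin{equation}\label{eq:E}
\frac1N\sum_iE_i^2\leq O(J^{d+4})\bigl(\ell^{-d}+L^{-\beta/4}\bigr)+o(1)=o(1).
\end{equation}
The martingale of one particle has jumps of size $L^{-1+o(1)}$ and predictable quadratic variation $L^{o(1)}$. Applying Freedman's inequality \cite{Freedman} to each element of the real Fourier basis gives $\max_i|M_i|\leq L^{o(1)}$. Since $|E_i|\leq L^{o(1)}$, it follows from \eqref{eq:dynkin} that
\begin{equation}\label{eq:maxI}
\max_i|I_i|\leq L^{o(1)}.
\end{equation}

Let $V=\sum_i\int_0^T\sum_s\Phi_{t,s}(x_i,\xi_i)^2\,\mathrm dt$ and $q=\sum_{j,s}(F_s^j)^2$. Then $\E_\mu q\leq C\kappa^2$, and
\[
\sum_s\Phi_{t,s}(x,\xi)^2\leq2|\nabla\psi_t(x)|_2^2\,q(\xi)+L^{-3+o(1)}.
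\]
The trigonometric polynomial $|\nabla\psi_t|_2^2$ has $L^{o(1)}$ coefficients, each at most $L^{-2+o(1)}$. Lemma~\ref{lem:averages} therefore shows that the average of $|\nabla\psi_t(x_i)|_2^2\,q(\xi_i)$ over the particles is at most $C\kappa^2\|\nabla\psi_t\|_2^2+o(L^{-2})$. By \eqref{eq:energy},
\begin{equation}\label{eq:V}
V\leq C\kappa^2N.
\end{equation}

\smallskip
\emph{Step 3: The terms $I_i$.}
A legal move induces a move $s$ for each particle $i$; denote the corresponding value of $\Phi_{t,s}$ by $\Phi^{(i)}$. For a given legal move, at most $C\ell^d$ of these values are nonzero. Put $\lambda=L^{-\beta/4}$. For $y\in\{-1,1\}^N$, define
\[
\Gamma(y)=\lambda\sum_iy_iI_i-\lambda^2\int_0^T\sum_{\sigma'}\Bigl(\sum_iy_i\Phi^{(i)}\Bigr)^2\mathrm dt.
\]
Lemma~\ref{lem:reversal} with $G=\lambda\sum_iy_i\Phi^{(i)}$ shows that $\E e^{\Gamma(y)}\leq1$ for the stationary process. By Markov's inequality, the bound
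\begin{equation}\label{eq:signs}
2^{-N}\sum_ye^{\Gamma(y)}\leq\exp(2L^{d-\beta})
\end{equation}
fails with stationary probability at most $\exp(-2L^{d-\beta})$. This event is invariant under relabeling the particles. By (W1), it therefore fails with probability at most $\exp(-L^{d-\beta})$ for our process. The unit sphere of functions $\psi$ has a $\frac12$-net with at most $5^{|\cK|}=\exp(L^{o(1)})$ elements, so we may assume \eqref{eq:signs} throughout this net.

Fix a trajectory satisfying \eqref{eq:maxI}, \eqref{eq:V}, and \eqref{eq:signs}. Choose the signs $y_i$ independently with means $w_i=\lambda I_i/2$. By \eqref{eq:maxI}, we have $|w_i|\leq L^{-\beta/4+o(1)}$. This law has relative entropy at most $\sum_iw_i^2$ with respect to the uniform law on signs. Under it,
\[
\E_y\Bigl(\sum_iy_i\Phi^{(i)}\Bigr)^2\leq\bigl(1+C\ell^d\max_iw_i^2\bigr)\sum_i(\Phi^{(i)})^2\leq2\sum_i(\Phi^{(i)})^2.
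\]
The variational formula for entropy and \eqref{eq:signs} give
\[
\lambda\sum_iw_iI_i-2\lambda^2V\leq\sum_iw_i^2+2L^{d-\beta}.
\]
Substituting the values of $w_i$, we obtain
\begin{equation}\label{eq:I}
\sum_iI_i^2\leq8V+8L^{d-\beta/2}\leq C\kappa^2N.
\end{equation}
Since $\psi\mapsto(I_i)_i$ is linear, this bound extends from the net to all $\psi$ with a larger $C$.

\smallskip
\emph{Step 4: Passing to the conditional law.}
Assume $v_n\neq0$, and give each red particle the weight $b_i=v_n(x_i(0))$. These weights are known at the start of the interval. A legal move changes $\Psi$ for boundedly many particles. Hence, the martingale with terminal value $\frac1m\sum_{i\in A}b_iM_i$ has jumps at most $L^{-1+o(1)}m^{-1/2}\|v_n\|$ and predictable quadratic variation at most $L^{o(1)}m^{-1}\|v_n\|^2$. Recall that $m\geq\theta N$ and $d\geq2$. Freedman's inequality, applied to each element of the Fourier basis, bounds this terminal value by $L^{-1/2+o(1)}\|v_n\|$ for all $\psi$, with overwhelming probability.

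Combining this with \eqref{eq:dynkin}, \eqref{eq:E}, and \eqref{eq:I}, we see that
\[
Y=\frac1{\|v_n\|}\sup_\psi\Bigl|\frac1m\sum_{i\in A}b_i\bigl(\psi(x_i(T))-\psi_0(x_i(0))\bigr)\Bigr|
\]
is at most $C\kappa/\sqrt\theta$ with overwhelming probability. Since $Y\leq L^{o(1)}$ always, Markov's inequality shows that $\E[Y\mid\cG_{n'}]\leq C\kappa/\sqrt\theta+o(1)$ with overwhelming probability.

By Lemma~\ref{lem:coins}, the hidden words before and after time $n$ are independent given $\cG_{n'}$. Therefore, the conditional expectation of $\frac1m\sum_{i\in A}b_i\psi(x_i(T))$ is $\langle v_{n'},\psi\rangle$, and
\[
\sup_\psi|\langle v_{n'},\psi\rangle-\langle v_n,\psi_0\rangle|\leq\bigl(C\kappa/\sqrt\theta+o(1)\bigr)\|v_n\|.
\]
The map $\psi\mapsto\psi_0$ has Fourier multiplier $\exp(-4\pi^2(k\cdot\bar Qk)T/L^2)$. This differs from the multiplier of $P_T$ by at most $C\kappa$, uniformly in $k$ and $T$. By \eqref{eq:gram}, we may assume $|\hat v_n|_2\leq2\|v_n\|$. Taking $\kappa$ small in terms of $\eps$ and $\theta$ completes the proof.
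\end{proof}

\section{Proof of Cutoff}\label{sec:finish}

For $j\geq0$, let $W_j=[jL^2,(j+2\eps)L^2]$. By the definition of $\tau$, each window $W_j\subset[0,\tau)$ contains an integer time $n_j$ that is not rough. Consecutive times chosen in this way differ by between $(1-2\eps)L^2$ and $(1+2\eps)L^2$. The colored process is a projection of the labeled process, so it suffices to prove the upper bound for the labeled process and the lower bound for the colored one.

\subsection{The Upper Bound}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Fix $\delta,\theta\in(0,1)$, and start from any state. Run the chain for time $\delta L^2\log L$, condition as in Lemma~\ref{lem:warm}, and reset the time to $0$. The conditioning changes the law by $o(1)$ in total variation. Let $n=\lceil(1+\delta)t_L\rceil$, and let $\eps$ be small in terms of $\delta$.

Consider $v=v^{(m)}$ for some $m\geq\theta N$. We always have $\|v_n\|^2\leq\|v_0\|^2\leq m$. Work on the event, of overwhelming probability, that all times up to $n$ are regular and the conclusions of Propositions~\ref{prop:smoothing} and~\ref{prop:tracking} hold. If $\tau\leq n$, then $\|v_n\|^2\leq L^{-3d}$.

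Suppose instead that $\tau>n$. Since $(1+v_{n_0})/m$ is a probability vector, every coordinate of $\hat v_{n_0}$ has absolute value at most $2$. The time $n_0$ is not rough, so $\|v_{n_0}\|^2\leq CJ^d$. Since the zero mode vanishes, Proposition~\ref{prop:tracking} and \eqref{eq:gram} give
\[
\sqrt{1-\eps}\,\|v_{n_{j+1}}\|\leq|\hat v_{n_{j+1}}|_2\leq\bigl(e^{-\gamma(1-2\eps)}+\eps+o(1)\bigr)\|v_{n_j}\|.
\]
We iterate this estimate and use the monotonicity of the norm. If $\eps$ is small enough, both cases lead to
\[
\E\|v_n^{(m)}\|^2\leq L^{o(1)}e^{-2(\gamma-C\eps)n/L^2}+O(L^{-3d})\leq L^{-d(1+\delta/2)},
\]
uniformly in $m$. Thus, the right-hand side of Proposition~\ref{prop:exposure} is $o(1)$.

Since $D\leq1$, Theorem~\ref{thm:HKS} shows that the density $f$ of $\eta_n$ satisfies $\E_\nu|f-1|=o(1)$. Condition further on the event $f(\eta_n)\leq2$, which has probability $1-o(1)$. The new density is bounded and tends to $1$ in $L^1$, so its entropy is $o(1)$. The left-hand side of Proposition~\ref{prop:exposure} is an average over $\eta_n$ of nonnegative conditional entropies, so this conditioning multiplies it by at most $1+o(1)$.

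Let $\alpha_t$, for $t\geq n$, be the law of the conditioned process, and let $|A|=\lceil\theta N\rceil$. We have shown that $\E_A[H_A(\alpha_n)]=o(1)$, and by monotonicity the same bound holds at all later times. The configuration at each such time is still balanced with overwhelming probability. Lemma~\ref{lem:last} and \eqref{eq:production} yield
\[
\frac{\mathrm d}{\mathrm dt}H(\alpha_t\mid\pi)\leq-\frac c{\theta L^2}\bigl(H(\alpha_t\mid\pi)-o(1)\bigr)\qquad(t\geq n).
\]
The entropy is initially at most $N\log(L^d)$. It is therefore $o(1)$ after an additional time $C\theta L^2\log L$. By Pinsker's inequality, the original chain is within $o(1)$ of $\pi$ in total variation at time
\[
(1+\delta)t_L+(\delta+C\theta)L^2\log L+1,
\]
uniformly in the initial state. Since $\delta$ and $\theta$ are arbitrary, this proves the upper bound.
\end{proof}

\subsection{The Lower Bound}
As in the method of D.~Wilson \cite{DWilson}, we use a slow Fourier mode as a distinguishing statistic. Propositions~\ref{prop:smoothing} and~\ref{prop:tracking} replace the eigenfunction equation.

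\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
By the hypothesis on the colors, some union $S$ of color classes has $|S|/N$ bounded away from $0$ and $1$. Let $A=[N]$ and $a=\1_S-|S|/N$. Choose $\eta_0\sim\nu$, and give the labels in $S$ to the particles at which $\cos(2\pi x_1/L)$ is largest. This initial law is warm. It suffices to bound its distance from equilibrium, since the worst initial state is at least as far.

Let $s_n$ be the Euclidean norm of the coordinates of $\hat v_n$ with $|k|_2=1$. By Lemma~\ref{lem:averages}, the particles are asymptotically equidistributed, so with overwhelming probability
\[
s_0\geq\frac1N\sum_ia(i)\cos\bigl(2\pi\sigma_0(i)_1/L\bigr)=\frac{\sin(\pi|S|/N)}\pi+o(1).
\]
Hence, there is a constant $\Theta\geq2$, depending only on $\delta_0$, such that $\|v_0\|\leq1\leq\Theta s_0$. From now on, constants may depend on $\Theta$.

Fix $\delta\in(0,1)$, let $n_*=\lfloor(1-\delta)t_L\rfloor$, and let $\eps$ be small. Work on the same event of overwhelming probability as before, and use $n_0=0$. We claim that the times $n_j\leq n_*$ chosen in windows $W_j\subset[0,\tau)$ satisfy
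\begin{equation}\label{eq:cone}
\|v_{n_j}\|\leq\Theta s_{n_j}\qquad\text{and}\qquad s_{n_j}\geq e^{-(\gamma+C\eps)j}s_0.
\end{equation}
Suppose this holds for $j$. Proposition~\ref{prop:tracking} gives
\[
s_{n_{j+1}}\geq\bigl(e^{-\gamma(1+2\eps)}-\eps\Theta\bigr)s_{n_j},
\]
which proves the second inequality for $j+1$. Every other nonzero frequency has $|k|_2^2\geq2$. By \eqref{eq:gram}, those coordinates of $\hat v_{n_j}$ have squared norm at most $(\Theta^2-1+o(1))s_{n_j}^2$. Since $n_{j+1}$ is not rough, another application of Proposition~\ref{prop:tracking} gives
\[
\|v_{n_{j+1}}\|^2\leq(1+C\eps)\bigl(1+e^{-\gamma}(\Theta^2-1)\bigr)s_{n_{j+1}}^2\leq\Theta^2s_{n_{j+1}}^2
\]
when $\eps$ is small. This proves \eqref{eq:cone}.

Every integer $n\leq\min(\tau,n_*)$ comes at most $2L^2$ after one of these times. Applying Proposition~\ref{prop:tracking} once more, we obtain
\begin{equation}\label{eq:slow}
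s_n\geq c\,e^{-(\gamma+C\eps)n/L^2}\geq L^{-d/2+\delta d/4}.
\end{equation}
If $\tau\leq n_*$, then \eqref{eq:slow} at $n=\tau$ and \eqref{eq:gram} contradict Proposition~\ref{prop:smoothing}. Thus, \eqref{eq:slow} holds at $n=n_*$.

For $|k|_2=1$, define
\[
Y_k(\sigma)=\frac1N\sum_ia(i)\overline{e_k(\sigma(i))}.
\]
This is a function of the colored configuration, and $\E[Y_k(\sigma_{n_*})\mid\cG_{n_*}]=\langle v_{n_*},e_k\rangle$. To bound its conditional variance, reveal the hidden words one at a time in chronological order. Let $\phi_h(x)$ be the conditional expectation of $e_k$ at the final position of the particle that occupies $x$ just after the $h$-th switch. If that switch acts on the sites $x$ and $y$, the corresponding martingale increment has absolute value at most $|\phi_h(x)-\phi_h(y)|/(2N)$. The function $\phi_{h-1}$ is obtained from $\phi_h$ by averaging these two values and then permuting. Therefore,
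\[
\sum|\phi_h|^2-\sum|\phi_{h-1}|^2=\tfrac12|\phi_h(x)-\phi_h(y)|^2.
\]
These differences sum to at most $N$, so the conditional variance is at most $1/(2N)$.

By \eqref{eq:slow} and Chebyshev's inequality, the event
\[
\max_{|k|_2=1}|Y_k|\geq L^{-d/2+\delta d/8}
\]
has probability $1-o(1)$ at time $n_*$. Under $\pi$, we have $\E[e_k(\sigma(i))\overline{e_k(\sigma(j))}]=-1/(L^d-1)$ for $i\neq j$. Since $\sum_ia(i)=0$, this gives $\E_\pi|Y_k|^2\leq2/N$, so the same event has $\pi$-probability $o(1)$. The total variation distance at time $n_*$ thus tends to $1$. Since $\delta$ is arbitrary, the proof of Theorem~\ref{thm:main} is complete.
\end{proof}

\section{Further Directions}\label{sec:future}

\subsection{The Width of the Transition}
Proposition~\ref{prop:corrector} carries no rate, so our proof locates the transition only to within $o(L^2\log L)$.

\begin{question}
Does the labeled exclusion process have a cutoff window of order $L^2$? If so, what is the limiting profile?
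\end{question}

\subsection{Few Holes}
The smoothing estimate uses the fact that every particle has two holes within distance $R$. This fails when the density of holes tends to $0$ quickly.

\begin{question}
Suppose the number of holes tends to infinity but is $o(L^d)$. For which growth rates does cutoff occur at the time $dL^2\log L/(8\pi^2D(N/L^d,d))$?
\end{question}

\end{document}
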